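\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\eps}{\varepsilon}

\title[Ultrahomogeneous geodesic spaces]{Ultrahomogeneous geodesic spaces, geodesic Ramsey classes and dynamics of their isometry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, with no compactness assumption, the complete separable geodesic metric spaces in which every isometry between finite subsets extends to the whole space. They are the spaces of constant curvature, the Urysohn space, and the Urysohn spaces with a bound on diameter and perimeter. We deduce which geodesic classes of finite metric spaces are Ramsey and which of the isometry groups are extremely amenable.
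\end{abstract}

\maketitle

\section{Introduction}

Kechris, Pestov and Todorcevic \cite{KPT} asked which classes of finite ordered metric spaces have the Ramsey and the ordering property. The first examples were the class of all ordered metric spaces (Ne\v{s}et\v{r}il \cite{N1}) and the classes of convexly ordered ultrametric spaces (Nguyen Van Th\'e \cite{NVT}). Many others are now known \cite{HN,ABH}, and all amalgamation classes defined by a set of distances have recently been treated \cite{HKNS}. Each of these results starts from a class given in advance. Showing that a list of examples is complete is a different problem. Hereditary Ramsey classes with joint embedding have the amalgamation property \cite{N2}, so one is led to classify ultrahomogeneous metric spaces. We do this here for geodesic spaces.

A metric space $X$ is \emph{ultrahomogeneous} when every isometry between finite subsets of $X$ is the restriction of an element of its isometry group $\iso(X)$. Its \emph{age} is the class of finite metric spaces that embed in it. A \emph{geodesic} is an isometric embedding of a compact interval, and $X$ is \emph{geodesic} when any two points are joined by one. A \emph{model space} is a real Hilbert space, a sphere of any radius in such a space with its intrinsic metric, or a real hyperbolic space of any negative curvature. The dimension is at least $1$ and may be infinite.

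For $0<\delta<\infty$ and $2\delta\leqslant C\leqslant 3\delta$, let $\M_{\delta,C}$ be the class of finite metric spaces in which
\[
d(x,y)\leqslant\delta \quad\text{and}\quad d(x,y)+d(y,z)+d(z,x)\leqslant C \quad\text{for all } x,y,z .
\]
We also allow $\delta=C=\infty$, which gives all finite metric spaces.

\begin{thm}\label{thm:1}
Let $X$ be a complete geodesic ultrahomogeneous metric space with more than one point. Then $X$ is a model space, or $X$ is a real tree, or the age of $X$ is one of the classes $\M_{\delta,C}$.
\end{thm}

Each $\M_{\delta,C}$ is the age of a unique complete separable ultrahomogeneous space $\U_{\delta,C}$. Here $\U_{\infty,\infty}$ is the Urysohn space \cite{U} and $\U_{\delta,3\delta}$ is the Urysohn sphere.

\begin{thm}\label{thm:2}
Up to isometry, the complete separable geodesic ultrahomogeneous spaces with more than one point are exactly the separable model spaces and the spaces $\U_{\delta,C}$.
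\end{thm}

In particular, universality is nearly a consequence of homogeneity. If such a space is unbounded and some pair of points has two midpoints, then it is the Urysohn space.

We now return to finite spaces. A class of finite ordered metric spaces has the \emph{Ramsey property} if for all members $A,B$ and every $k$ there is a member $Z$ such that every $k$-coloring of the ordered copies of $A$ in $Z$ is constant inside some ordered copy of $B$. It has the \emph{ordering property} if for every underlying space $A$ there is an underlying space $B$ such that every allowed ordering of $B$ contains every allowed ordering of $A$. Call a class $\K$ of finite metric spaces a \emph{geodesic amalgamation class} if
\begin{itemize}
\item it contains a two-point space and is closed under isometries and subspaces;
\item a metric on a finite set belongs to $\K$ whenever it is a limit of metrics in $\K$;
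\item any two points of a member of $\K$ have a midpoint in some larger member;
\item any two members can be amalgamated in $\K$ over a common nonempty subspace.
\end{itemize}

\begin{thm}\label{thm:3}
Let $\K$ be a geodesic amalgamation class. Then $\K$ is the class of underlying spaces of some Ramsey class of ordered metric spaces if and only if $\K=\M_{\delta,C}$ with $\delta=\infty$ or $C>2\delta$. In that case the class of all linear orderings of members of $\K$ has the Ramsey and the ordering property.
\end{thm}

A topological group is \emph{extremely amenable} if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point. Isometry groups carry the topology of pointwise convergence.

\begin{thm}\label{thm:4}
Let $X$ be as in theorem \ref{thm:2}. Then $\iso(X)$ is extremely amenable if and only if $X$ is $\ell_2$, a sphere in $\ell_2$, or one of the spaces $\U_{\delta,C}$.
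\end{thm}

For locally compact spaces, theorem \ref{thm:1} is classical and is due to Busemann \cite{Bu}, Wang \cite{W} and Tits \cite{T}. We use this case. Birkhoff \cite{Bi} characterized the finite-dimensional model spaces by local uniqueness of geodesics together with extension of isometries between arbitrary subsets, and section \ref{sec:model} is in the spirit of his paper. Lebedeva and Petrunin \cite{LP} showed that real trees appear when local uniqueness is dropped. They also listed the known spaces that are homogeneous for finite sets and asked whether there are others. As far as we know, no classification was available when both local compactness and uniqueness of geodesics fail. This case, treated in section \ref{sec:bigons}, is the core of the paper.

The bound on perimeters is borrowed from Cherlin's catalogue of metrically homogeneous graphs \cite{Ch}. The positive half of theorem \ref{thm:3} is the real-valued analogue of a result of \cite{ABH} and rests on a general theorem of Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN}. In theorem \ref{thm:4}, the sphere is due to Gromov and Milman \cite{GM}, the spaces $\ell_2$ and $\U_{\infty,\infty}$ to Pestov \cite{P}, and the infinite-dimensional hyperbolic space to Duchesne \cite{D}. The case of the Urysohn sphere is also well known.

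\section{Geodesics and profiles}

Until the end of section \ref{sec:nobigons}, $X$ is as in theorem \ref{thm:1}. We write $|xy|$ for $d(x,y)$ and put
\[
[x,y]=\{z: |xz|+|zy|=|xy|\}.
\]
Let $\delta$ be the diameter of $X$ and $C$ the supremum of the perimeters of its triples. Then $2\delta\leqslant C\leqslant3\delta$. Since $X$ has geodesics of every length below $\delta$, homogeneity gives:
\begin{equation}\tag{E}
\text{if } |xy|\leqslant R<\delta, \text{ there is } y' \text{ with } y\in[x,y'] \text{ and } |xy'|=R .
\end{equation}
So a point $b$ can be \emph{moved away from} $z$ by $\eps$ when $|bz|+\eps<\delta$. It can be \emph{moved towards} $z$ by $\eps$ when $\eps\leqslant|bz|$. Either move changes $|bz|$ by exactly $\eps$, and every other distance from $b$ by at most $\eps$.

A \emph{profile} is a function of the form $t\mapsto|b\gamma(t)|$, where $b$ is a point and $\gamma$ is a geodesic. Profiles are $1$-Lipschitz, and translating the variable turns a profile into a profile. The main use of homogeneity is that profiles can be cut and pasted.

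\begin{lemma}\label{lem:paste}
Let $g$ and $g'$ be profiles which agree at two points $s<s'$. The function obtained from $g$ by replacing it with $g'$ on $[s,s']$ is a profile.
\end{lemma}

\begin{proof}
Let them come from $(b,\gamma)$ and $(b',\gamma')$. Some isometry of $X$ takes $(b',\gamma'(s),\gamma'(s'))$ to $(b,\gamma(s),\gamma(s'))$. Replace $\gamma$ on $[s,s']$ by the image of $\gamma'$. The new path has the same endpoints and the same length, so it is a geodesic.
\end{proof}

A \emph{bigon} is a pair of distinct geodesics with the same domain and the same endpoints. We say that $X$ has \emph{small bigons} if it has bigons of arbitrarily small length. We say that $X$ \emph{branches} if two distinct geodesics with the same domain agree on a nondegenerate interval. To prove theorem \ref{thm:1}, we show that a space with small bigons has age $\M_{\delta,C}$, that a branching space without small bigons is a real tree, and that a space which does not branch is a model space.

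\section{Spaces with small bigons}\label{sec:bigons}

In this section $X$ has small bigons. Call a finite metric space \emph{generic} if all its distances are less than $\delta$ and any three distinct points have perimeter less than $C$ and satisfy the strict triangle inequalities. The generic metrics on a finite set form an open convex set.

\subsection{Four points - Steering a geodesic}

We first show that nearby points have a common prolongation.

\begin{lemma}\label{lem:common}
For every $\eta>0$ there is $\tau\in\,]0,\eta]$ with the following property. If $\eta<|xz|<\delta-\eta$ and $z_1,z_2$ are within $\tau$ of $z$, then there is $y$ with $z_1,z_2\in[x,y]$ and $|xy|\leqslant|xz|+\eta$.
\end{lemma}

\begin{proof}
Take a bigon $\gamma,\gamma':[0,\ell]\to X$ from $p$ to $q$ with $\ell\leqslant\eta/2$. Let $6\tau$ be the maximum of $|\gamma(t)\gamma'(t)|$, so that $6\tau\leqslant\ell$, and put $R=|xz|+\tau$. Move $z_i$ away from $x$ to a point $z_i'$ with $|xz_i'|=R$. Then $|z_1'z_2'|\leqslant6\tau$, so $|z_1'z_2'|=|\gamma(t)\gamma'(t)|$ for some $t$. By (E), there is $x'$ with $p\in[q,x']$ and $|x'p|=R-t$. Some isometry takes $(x',\gamma(t),\gamma'(t))$ to $(x,z_1',z_2')$. Let $y$ be the image of $q$.
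\end{proof}

Fix $b,x,y$ with $T=|xy|>0$, and put $\beta=|bx|$, $\beta'=|by|$. A profile on $[0,T]$ is \emph{admissible} if its end values are $\beta$ and $\beta'$. By homogeneity, these are exactly the profiles of $b$ along geodesics from $x$ to $y$. Let $f^+$ and $f^-$ be their pointwise supremum and infimum. Both are $1$-Lipschitz. We do not yet know that they are profiles.

\begin{lemma}\label{lem:envelope}
Let $f=f^+$ (resp.\ $f=f^-$), and let $J$ be a component of the set $\{t\in\,]0,T[\,:0<f(t)<\delta\}$. Then $f$ is concave (resp.\ convex) on $J$, with slopes in $\{1,-1\}$.
\end{lemma}

\begin{proof}
We treat $f=f^+$. For $f^-$, reverse all comparisons between profiles and exchange ``towards'' with ``away from''. The only formula which needs a further change is given in claim \ref{cl:valley}.

Given two admissible profiles and a time $t$, lemma \ref{lem:paste} provides a third which dominates the first everywhere and the second at $t$. Hence for every $\eps>0$ there is an admissible $g_0$ with $f-\eps<g_0\leqslant f$.

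\begin{claim}\label{cl:barrier}
If a profile $g$ on a subinterval of $[0,T]$ satisfies $g<f$ at both ends, then $g\leqslant f$.
\end{claim}

Choose $g_0$ larger than $g$ at these two ends. If $g(t)>f(t)$, then $g$ meets $g_0$ on both sides of $t$. Pasting gives an admissible profile which exceeds $f$ at $t$, and this is absurd.

Say that $t\in J$ is \emph{bent} if there is no nondegenerate interval with endpoint $t$ on which $f$ is affine with slope $\pm1$.

\begin{claim}\label{cl:bent}
At most one point of $J$ is bent.
\end{claim}

Suppose that $t<t'$ are bent. Take $\eta$ so small that the closed $2\eta$-neighborhoods of $t$ and $t'$ are disjoint and contained in $J$, and that $10\eta<f<\delta-10\eta$ at both points. Let $\tau$ be given by lemma \ref{lem:common}. Since $t$ is bent, there is $\mu\in\,]0,\tau]$ such that
\[
|f(t+u)-f(t)|\leqslant\tau-\mu \quad\text{for } |u|\leqslant\tau ,
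\]
and we may assume the same at $t'$. Let $\eps=\mu/3$, and let $g_0$ be as above, coming from $b$ and a geodesic $\gamma$.

Put $x_1=\gamma(t-2\eta)$. Move $\gamma(t)$ by $\tau$ away from $b$ to get $z^+$, and by $\tau$ towards $b$ to get $z^-$. By lemma \ref{lem:common}, there is $y_1$ with $z^\pm\in[x_1,y_1]$ and $|x_1y_1|\leqslant3\eta$. Let $g^\pm$ be the profile of $b$ along a geodesic from $x_1$ to $y_1$ through $z^\pm$, parametrized by an interval $[t-2\eta,s]$. Then $s\leqslant t+\eta$, and $z^\pm$ is reached at a time $t^\pm$ within $\tau$ of $t$. Therefore
\[
g^+(t^+)>f(t^+)\qquad\text{and}\qquad g^-(t^-)\leqslant f(t^-)-\mu<g_0(t^-).
\]
If we had $g^+(s)<f(s)$, then moving $b$ slightly towards $x_1$ would contradict claim \ref{cl:barrier}. So $g^-(s)=g^+(s)\geqslant g_0(s)$. Thus $g^-$ meets $g_0$ at $t-2\eta$ and again after $t^-$, and we can paste this piece of $g^-$ into $g_0$.

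Do the same near $t'$. The resulting profile is at most $f-\mu$ at some time on each side of $t+2\eta$, and it exceeds $f-\eps$ at $t+2\eta$. Now move $b$ by $2\eps$ away from the point with parameter $t+2\eta$. This contradicts claim \ref{cl:barrier}.

\begin{claim}\label{cl:valley}
There is no $t\in J$ with $f(t+u)=f(t)+|u|$ for all small $u$.
\end{claim}

Suppose that this holds for $|u|\leqslant\eta$, where $2\eta<f(t)<\delta-2\eta$. Take a bigon of length $\ell\leqslant\eta$ from $p$ to $q$ whose two sides pass through distinct points $z,z'$ at the same time. Fix $0<\eps<|zz'|$. Let $b'$ start at $z$ and move away from $z'$ along a geodesic until $|b'z'|=f(t)+2\eta$. The quantity
\[
\tfrac12(|b'p|+|b'q|-\ell)
\]
starts at $0$ and ends above $f(t)$. Stop when it equals $f(t)-\eps$. The two profiles of $b'$ along the bigon can then be translated to an interval containing $t$ so that they equal $f-\eps$ at both ends. Being $1$-Lipschitz, they are at least $f-\eps$ throughout. But $|b'z'|=|b'z|+|zz'|$, so one of them exceeds $f$ somewhere, against claim \ref{cl:barrier}. (For $f^-$ one excludes $f(t+u)=f(t)-|u|$, by stopping when $\frac12(|b'p|+|b'q|+\ell)=f(t)+\eps$.)

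To finish, let $O\subset J$ be the open set of points near which $f$ is affine with slope $\pm1$. By claim \ref{cl:bent}, all points of $J\smallsetminus O$ but one are endpoints of components of $O$, so $J\smallsetminus O$ is countable. The points near which $f$ is not concave form a closed subset of it. If this subset is nonempty, it has an isolated point $t$. On each side of $t$ the function $f$ is then locally concave with slopes $\pm1$, hence affine close to $t$. As $f$ is not concave near $t$, this contradicts claim \ref{cl:valley}.
\end{proof}

\begin{lemma}\label{lem:steer}
With the notation above:
\begin{enumerate}[(i)]
\item If $0\leqslant t\leqslant\frac12(T+\beta'-\beta)$ and $\beta+t<\delta$, there is $w\in[x,y]$ with $|xw|=t$ and $|bw|=\beta+t$.
\item Every generic triangle embeds in $X$.
\item If $b,x,y$ form a generic triangle and $0\leqslant t<\frac12(T+\beta-\beta')$, there is $w\in[x,y]$ with $|xw|=t$ and $|bw|=\beta-t$.
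\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume $t>0$. A small bigon can be inserted at any interior point of a geodesic, so $f^+>0$ on $]0,T[$. By lemma \ref{lem:envelope}, $f^+$ rises from $\beta$ with slope $1$, possibly for no time at all. It does so until it reaches $\delta$, or reaches time $T$, or starts to fall with slope $-1$. In the last case it falls until time $T$. Hence $f^+(u)=\beta+u$ for every $u$ in the range allowed in (i).

It remains to see that the supremum is attained. For $w\in[x,y]$ put $e(w)=\beta+|xw|-|bw|\geqslant0$. Suppose first that $t+\eps$ is still in the allowed range for some $\eps>0$. Choose $w_0\in[x,y]$ with $|xw_0|=t+\eps$ and $e(w_0)<\eps$. Given $w_n$ with $e(w_n)<2^{-n}\eps$, apply the previous paragraph to $b,x,w_n$, for which the allowed range ends at $|xw_n|-e(w_n)/2$. We get $w_{n+1}\in[x,w_n]$ with
\[
|w_nw_{n+1}|=2^{-n-1}\eps\qquad\text{and}\qquad e(w_{n+1})<2^{-n-1}\eps .
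\]
The limit of $(w_n)$ is as required. If $t$ is the end of the range, advance by $t/2$, then from the point obtained by $t/4$, and so on, and pass to the limit.

(ii) By (i), we can shorten one side of a triangle of $X$ and lengthen another by the same amount, provided the triangle inequalities persist and the lengthened side stays below $\delta$. Let $0<P<C$. Since $X^3$ is connected, some triple has perimeter $P$. Two transfers from the longest to the shortest side make it equilateral, and therefore generic. The generic triangles of perimeter $P$ form a convex open subset of a plane, so further transfers reach all of them.

(iii) We first check that $f^-<\delta$. Suppose $f^-(u)=\delta$. By (ii), for small $\eps$ there is a profile on $[0,T]$ with end values $\beta+\eps$ and $\beta'+\eps$. If its value at $u$ is $\delta$, move its base point by $\eps/2$ towards the point with parameter $u$. We obtain a profile above $f^-$ at both ends and below $f^-$ at $u$, against claim \ref{cl:barrier} for $f^-$.

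Whenever $\beta>0$ and $f^-<\delta$, lemma \ref{lem:envelope} gives $f^-(u)=\beta-u$ for $u\leqslant\frac12(T+\beta-\beta')$, since this bound is at most $\beta$. Now repeat the construction of $(w_n)$ with $e(w)=|bw|-\beta+|xw|$ and $\eps<\delta-\beta$. The formula for $f^-$ applies to each triple $b,x,w_n$, because its admissible profiles are at most $\beta+e(w_n)/2<\delta$.
\end{proof}

\subsection{Many points - Reaching universality}

Lemma \ref{lem:steer} controls two distances at a time. The obstacle to controlling more is that once some of them vary at unit speed, another one might be forced to do so as well. The next two lemmas remove this obstacle.

\begin{lemma}\label{lem:align}
Let $h=|uv|>0$ and $h<|cu|<\delta-2h$. For each $\sigma\in\{1,0,-1\}$ there is $c'$ with $|cc'|\leqslant h$ and $|c'v|-|c'u|=\sigma h$.
\end{lemma}

\begin{proof}
For $\sigma=1$, use lemma \ref{lem:steer}(i) to move $c$ towards $u$ and away from $v$ by $\frac12(|cu|+h-|cv|)\leqslant h$. The case $\sigma=-1$ is symmetric. The value $0$ is taken along one of these two moves.
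\end{proof}

\begin{lemma}\label{lem:unlock}
Let $h=|uv|>0$ and $u\in[y,v]\cap[c,v]$. Assume that the triangle $y,u,c$ remains generic whenever its sides are changed by at most $4h$. Then there is $c'$ with $c\in[y,c']$, $|cc'|\leqslant4h$ and $|c'u|=|c'v|$.
\end{lemma}

\begin{proof}
Put $\alpha=|yc|$, $\beta=|uc|$, $\rho=|yu|$, and $t=\frac12(\alpha+\rho-\beta)$. By lemma \ref{lem:steer}(ii) there is $c_0$ with $|yc_0|=\alpha+3h$ and $|uc_0|=\beta$. By lemma \ref{lem:align} there is $c_1$ within $h$ of $c_0$ with $|c_1u|=|c_1v|$.

The triangle $y,u,c_1$ is generic and $\frac12(|yc_1|+\rho-|uc_1|)>t$. So lemma \ref{lem:steer}(iii) gives $m\in[y,c_1]\cap[y,u]$ with $|ym|=t$. Then $|vm|=\rho-t+h$ and
\[
\tfrac12(|mc_1|+|vc_1|-|vm|)\geqslant\tfrac12(\alpha+\beta-\rho)=\alpha-t .
\]
Lemma \ref{lem:steer}(i) now gives $c_2\in[m,c_1]$ with $|mc_2|=\alpha-t$ and $|vc_2|=\beta+h$. We have $|yc_2|=\alpha$ and $\beta\leqslant|uc_2|\leqslant|um|+|mc_2|=\beta$. Hence some isometry fixes $y,u,v$ and takes $c_2$ to $c$. Let $c'$ be the image of $c_1$.
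\end{proof}

Let $B\subset X$ be finite, nonempty and generic. The \emph{type} of a point $y$ over $B$ is the vector $(|yb|)_{b\in B}$. A vector in $\R^B$ is \emph{generic} if adding a new point at these distances from $B$ gives a generic space. Such vectors form an open convex set. We use the supremum norm on $\R^B$.

\begin{lemma}\label{lem:move}
If $y$ has a generic type $p$ over $B$ and $q\in\R^B$ is generic, then there is $w$ of type $q$ with $|yw|=\|q-p\|$.
\end{lemma}

\begin{proof}
Say that $s\in\{1,-1\}^B$ is \emph{available at $y$} if there is $w\neq y$ with
\begin{equation}\label{eq:signs}
|wa|=|ya|+s_a|yw|\qquad\text{for all } a\in B .
\end{equation}
Every point of $[y,w]$ then satisfies \eqref{eq:signs} too. Say that $s$ is \emph{available} if it is so at all points of generic type.

Suppose that $s$ is available and $p+ts$ is generic, with $t>0$. Order the points $w$ satisfying \eqref{eq:signs} and $|yw|\leqslant t$ by letting $w$ precede $w'$ when $w\in[y,w']$. By completeness, chains have upper bounds. By availability, a maximal element has $|yw|=t$. So the lemma holds for $q=p+ts$. An arbitrary $q-p$ is $\|q-p\|$ times a convex combination of sign vectors. Thus $p$ can be joined to $q$, within the generic vectors, by a polygonal path of length $\|q-p\|$ whose directions are sign vectors. It is therefore enough to prove that all sign vectors are available. We use induction on $|B|$.

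The case $|B|=1$ is (E). For $|B|=2$, lemma \ref{lem:steer}(i) and (iii) give all sign vectors except $(1,1)$. For the latter, realize $p+(t,t)$ for a small $t$, using lemma \ref{lem:steer}(ii). Move from there in the direction $(-1,-1)$ to a point of type $p$, and send this point to $y$ by an isometry fixing $B$.

Let $|B|\geqslant3$, and suppose first that $s_c=1$ for some $c\in B$. Fix $b\in B\smallsetminus\{c\}$ and put $E=B\smallsetminus\{b,c\}$. Call a pair of points $(b',c')$ \emph{good} if \eqref{eq:signs} has a solution $w\neq y$ after $b,c$ are replaced by $b',c'$, with the same signs. Otherwise call it \emph{bad}. By homogeneity this depends only on the distances in $E\cup\{y,b',c'\}$. Say that $b''$ \emph{follows} $b'$ if $|yb''|=|yb'|+s_b|b'b''|$, and that $c''$ follows $c'$ if $|yc''|=|yc'|+|c'c''|$. By the triangle inequality, a solution $w$ for the following points is also a solution for the points they follow. So a bad pair stays bad when either entry is replaced by a point which follows it.

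Assume that $(b,c)$ is bad. We will find $c'$ and a nonempty open set $O$ such that $(b',c')$ is bad for all $b'\in O$.

Fix $e\in E$. By induction, there is $b_1\neq b$ such that, in going from $b$ to $b_1$, the distances to $y$ and $c$ change by $s_b|bb_1|$ and those to the points of $E\smallsetminus\{e\}$ by $\pm|bb_1|$. All points of $[b,b_1]$ share this property. By lemma \ref{lem:steer}(i), after replacing $b_1$ by one of them, we may assume that the distance to $e$ also changes by $\pm|bb_1|$. We may further take $h=|bb_1|$ so small that $B\cup\{y\}$ remains generic whenever its distances are changed by at most $10h$. Apply lemma \ref{lem:unlock} with $\{u,v\}=\{b,b_1\}$, where $u$ is the one nearer to $y$. We get a point $c'$ which follows $c$, lies within $4h$ of it, and satisfies $|c'b|=|c'b_1|$. Call this distance $r$.

All midpoints $z$ of $b$ and $b_1$ have the same type $p_0$ over $E\cup\{y\}$. They follow $b$, so all pairs $(z,c')$ are bad. Moreover, $|zc'|$ takes every value in $]r-h/2,r+h/2[$. Indeed, by lemma \ref{lem:steer} we can travel from $b$ towards $b_1$, first moving away from $c'$ for any time $t\in\,]0,h/2[$ and then towards $c'$ for the time $h/2-t$. Hence
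\begin{equation}\label{eq:bad}
(z,c') \text{ is bad whenever } z \text{ has type } p_0 \text{ and } \bigl||zc'|-r\bigr|<h/2 .
\end{equation}
Let $O$ be the open set of points $b'$ such that $\bigl||b'c'|-r\bigr|<h/4$ and whose type $q_0$ over $E\cup\{y\}$ satisfies
\[
\max_{a\in E}|q_0(a)-p_0(a)|<s_b\,(q_0(y)-p_0(y))<h/4 .
\]
The induction hypothesis, applied at a midpoint $z$ with $|zc'|=r$, shows that $O$ is nonempty. Applied at $b'\in O$, it gives $z$ of type $p_0$ with $|zb'|=s_b(q_0(y)-p_0(y))<h/4$. Then $b'$ follows $z$, so $(b',c')$ is bad by \eqref{eq:bad}.

On the other hand, by induction there are points $w\neq y$ arbitrarily close to $y$ which satisfy the equations \eqref{eq:signs} for $E\cup\{c'\}$. Fix $b'\in O$. By lemma \ref{lem:align}, moving $b'$ by at most $|yw|$ makes the remaining equation true. If $|yw|$ is small, the new point is still in $O$. This is a contradiction.

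Only $s=(-1,\dots,-1)$ is left. As $|B|\geqslant3$, it is a positive multiple of the sum of the sign vectors with exactly one entry $1$. So $p+ts$ is the type of some point when $t$ is small. From that point we can return to type $p$ in the direction $-s$, and homogeneity shows that $s$ is available at $y$.
\end{proof}

\begin{lemma}
The age of $X$ is $\M_{\delta,C}$.
\end{lemma}

\begin{proof}
The age is contained in $\M_{\delta,C}$ by the definition of $\delta$ and $C$. For the converse, we first check that $X$ has generic subspaces of every size. Given one, choose a point $y$ in it and a point $w\neq y$ very close to $y$. Use lemma \ref{lem:align} to move each of the other points so that it becomes equidistant from $y$ and $w$. Since $C\geqslant2\delta$, the result is generic.

By lemma \ref{lem:move}, we can change one distance in a generic subspace, as long as the metric stays generic, by moving one point by the amount of the change. Let $d_0$ be the metric of a generic $n$-point subspace, and let $d_1\in\M_{\delta,C}$ be a metric on $n$ points. The segment from $d_0$ to $d_1$ consists of generic metrics, except perhaps for $d_1$. So there is a sequence of generic metrics from $d_0$ converging to $d_1$, in which one distance changes at each step and each distance varies monotonically. The total displacement of the $n$ points is finite. They therefore converge, and their limits realize $d_1$.
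\end{proof}

\section{Spaces without small bigons}\label{sec:nobigons}

\subsection{Branching geodesics - Real trees}\label{sec:trees}

\begin{lemma}
If $X$ branches and has no small bigons, then $X$ is a real tree.
\end{lemma}

\begin{proof}
There are $\rho>0$ and geodesics $\gamma,\gamma':[-\rho,\rho]\to X$ which agree on $[-\rho,0]$ and differ at arbitrarily small positive times. We may assume that there is no bigon of length at most $\rho$. Then $\varphi(t)=|\gamma(t)\gamma'(t)|$ is positive on $]0,\rho]$.

Fix $x$ and $r>0$. For $r<|xy|\leqslant\rho$, let $\pi(y)$ be the point of $[x,y]$ at distance $r$ from $x$. This map is locally constant. Indeed, let $y'$ be close to $y$, put $R=\min(|xy|,|xy'|)$, and let $z\in[x,y]$ and $z'\in[x,y']$ be at distance $R$ from $x$. Since $|zz'|\leqslant2|yy'|$ is small, $|zz'|=\varphi(t)$ for some $t\in[0,R-r]$. Then $(x,z,z')$ is isometric to $(\gamma(t-R),\gamma(t),\gamma'(t))$, so $\pi(y)=\pi(y')$.

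Consequently, if $x$ is a midpoint of distinct points $p,q$, then every path from $p$ to $q$ which stays within $\rho$ of $x$ passes through $x$. So there is no simple closed curve of diameter at most $\rho/2$. Let $g\geqslant\rho$ be the infimum of the lengths of simple closed curves. Every arc of length less than $g/2$ is the unique geodesic between its endpoints, and every local geodesic of length less than $g$ is an arc. If $g=\infty$, it follows that $X$ is a real tree.

Suppose $g<\infty$, and put $\eps=\rho/10$ and $\beta=g/2-\eps$. Divide a simple closed curve of length at most $g+\eps$ by points $b,p,q$ into arcs $bp$ and $bq$ of length $\beta$ and an arc $pq$ of length $2t\in[2\eps,3\eps]$. All three arcs are geodesics. Using (E), prolong the common part of $\gamma$ and $\gamma'$ backwards as a local geodesic. Then $(\gamma(t-\beta),\gamma(t),\gamma'(t))$ is isometric to $(b,p,q)$. Hence the midpoint of the arc $pq$ lies on the arc $bp$, which is absurd.
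\end{proof}

\subsection{No branching - Constant curvature}\label{sec:model}

Assume now that $X$ does not branch. We construct a locally compact plane in $X$, in order to apply the following classical theorem \cite{Bu,W,T}: \emph{a proper geodesic space with more than one point, in which every isometry between sets of at most three points extends to the whole space, is a finite-dimensional model space.}

By (E), points at distance less than $\delta$ are joined by a unique geodesic. A \emph{line} is a local geodesic defined on $\R$. By (E) and the absence of branching, every nondegenerate geodesic extends to a unique line, and every arc of length at most $\delta$ of a line is a geodesic. By homogeneity, the function $t\mapsto|b\gamma(t)|$ along a line $\gamma$ is determined by its values at any two distinct times less than $\delta$ apart.

\begin{lemma}
If $\delta<\infty$, every line is an isometric circle of length $2\delta$. Every $x$ has a unique point $x^*$ at distance $\delta$, and all lines through $x$ contain $x^*$.
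\end{lemma}

\begin{proof}
Let $\gamma$ be a line with $\gamma(0)=x$. The function $\psi(t)=|x\gamma(t)|$ has a maximum at $\delta$, so it has equal values at the ends of arbitrarily short intervals containing $\delta$. It is symmetric about the middle of each such interval, and hence about $\delta$. So $\gamma(2\delta)=\gamma(0)$. As this holds for all lines, the first assertion follows.

Put $x^*=\gamma(\delta)$ and let $y$ be off $\gamma$ with $|xy|<\delta$. A triple of perimeter $2\delta$ is isometric to a triple on a line, so it lies on a line. Hence the perimeter of $(x,y,\gamma(t))$ differs from $2\delta$ for $0<t<\delta$. It is smaller than $2\delta$ at $t=0$, so it is at most $2\delta$ at $t=\delta$. This means that $|xy|+|yx^*|=\delta$. The same holds on $\gamma$, and by continuity everywhere. The remaining assertions follow.
\end{proof}

If $\delta=\infty$, all mentions of $x^*$ below should be ignored. If $X$ is a single line it is a model space, so assume that it is not. Call a set \emph{flat} if it contains the line through any two of its points at distance in $]0,\delta[$. For noncollinear $x,p,q$, let $\langle x,p,q\rangle$ be the least flat set containing them.

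\begin{lemma}
The space $\Pi=\langle x,p,q\rangle$ is a model space, and every triple of points of $X$ embeds in it.
\end{lemma}

\begin{proof}
A \emph{ray} at $x$ is the restriction to $]0,\delta[$ of a line $\gamma$ with $\gamma(0)=x$. Every $y\neq x,x^*$ lies on a unique ray $\nu_y$ at $x$. The ray opposite to $\alpha$ is written $-\alpha$. Given rays $\alpha,\mu$ at one point and $\alpha',\mu'$ at another, the function
\[
|\alpha(r)\mu(s)|-|\alpha'(r)\mu'(s)|
\]
vanishes identically as soon as it vanishes once, by homogeneity. So its sign is constant, and we use this sign to compare the \emph{angles} $\angle(\alpha,\mu)$ and $\angle(\alpha',\mu')$. The least angle is $\angle(\alpha,\alpha)$ and the greatest is $\angle(\alpha,-\alpha)$. When $y$ runs along a path avoiding $x$ and $x^*$, the angle $\angle(\alpha,\nu_y)$ takes all intermediate values, because $|\alpha(r)y|-|\alpha'(r)\mu'(|xy|)|$ is continuous in $y$.

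Let $\alpha,\beta$ be rays at $x$ which are not on one line.

\begin{claim}\label{cl:pasch}
The set $[\alpha,\beta]$ of rays at $x$ which meet $[a,b]$ is the same for all $a\in\alpha$ and $b\in\beta$.
\end{claim}

If $\mu(t)\in[a,b]$, then $\mu$ is the only ray $\nu$ with $\angle(\alpha,\nu)\leqslant\angle(\alpha,\mu)$ and $\angle(\beta,\nu)\leqslant\angle(\beta,\mu)$, since these inequalities force $\nu(t)=\mu(t)$. Taking $\nu=\beta$, we see that $\angle(\alpha,\mu)\leqslant\angle(\alpha,\beta)$. So for any $a'\in\alpha$ and $b'\in\beta$, some ray $\nu$ meeting $[a',b']$ has $\angle(\alpha,\nu)=\angle(\alpha,\mu)$. The uniqueness property of $\mu$ or that of $\nu$ now gives $\mu=\nu$.

\begin{claim}\label{cl:turn}
If $\mu\in[\alpha,\beta]$ and $\mu\neq\alpha,\beta$, then $\beta\in[\mu,-\alpha]$.
\end{claim}

Take $a\in\alpha$ and $a'\in-\alpha$ close to $x$, a point $b\in\beta$, and $m\in\mu\cap[a,b]$. By claim \ref{cl:pasch} at the vertex $a'$, the ray from $a'$ through $m$ meets $[x,b]$. By the same claim at $b$, the ray from $b$ through $x$ meets $[a',m]$. These two intersection points lie on the same two distinct lines, and they are less than $\delta$ apart. So they coincide. Their common value is not $x$, hence $\beta$ meets $[m,a']$.

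Put $H(\alpha,\beta)=[\alpha,\beta]\cup[\beta,-\alpha]$ and $\Gamma(\alpha,\beta)=H(\alpha,\beta)\cup H(\alpha,-\beta)$. For $\mu$ as in claim \ref{cl:turn},
\[
H(\alpha,\beta)=[\alpha,\mu]\cup[\mu,\beta]\cup[\beta,-\alpha]=H(\alpha,\mu).
\]
Three applications of claim \ref{cl:turn} give $-\mu\in[-\alpha,-\beta]$, so also $H(\alpha,-\beta)=H(\alpha,-\mu)$. The set $\Gamma(\alpha,\beta)$ is unchanged when $\alpha$ and $\beta$ are exchanged or replaced by their opposites. It follows that $\Gamma=\Gamma(\alpha,\beta)$ is closed under opposites, and that $\Gamma(\mu,\nu)=\Gamma$ for all $\mu,\nu\in\Gamma$ not on one line.

Take $\alpha=\nu_p$ and $\beta=\nu_q$. The union of $\{x,x^*\}$ and of the rays in $\Gamma$ is contained in $\Pi$. It is also flat. Indeed, let $u,v$ be points of it not collinear with $x$. It contains $[u,v]$. If $v\in[u,v']$ and $|uv'|<\delta$, then $\Gamma(\nu_u,\nu_{v'})=\Gamma(\nu_u,\nu_v)=\Gamma$, so it contains $v'$. Thus this union is $\Pi$. In particular $\Pi=\langle x,u,v\rangle$ for all such $u,v$. Among three noncollinear points of $\Pi$, some two are not collinear with $x$. Repeating the argument with one of these two as vertex, we see that any three noncollinear points of $\Pi$ generate $\Pi$.

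Every angle occurs between $\alpha$ and a ray of $H(\alpha,\beta)$, so every triple of $X$ embeds in $\Pi$. An isometry of $X$ which takes a noncollinear triple of $\Pi$ into $\Pi$ maps $\Pi$ onto itself. Since every angle occurs at every ray of $\Pi$, an isometry between collinear subsets of $\Pi$ is induced by an isometry between noncollinear triples of $\Pi$. So $\Pi$ is homogeneous for triples.

It remains to check that $\Pi$ is proper. The rays of $\Gamma$ are the $\nu_y$ with $y$ on a closed quadrilateral, which is compact. It therefore suffices to show that $y\mapsto\nu_y(t)$ is continuous for each $t$. Given $\eps>0$, choose a ray $\mu\neq\alpha$ with $|\alpha(t)\mu(t)|<\eps$, by taking it through a point near $\alpha(t)$ off the line of $\alpha$. If $y_n\to y$, then $\nu_{y_n}(|xy|)\to y$. So eventually $\angle(\nu_{y_n},\nu_y)<\angle(\alpha,\mu)$, and then $|\nu_{y_n}(t)\nu_y(t)|<\eps$.
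\end{proof}

\begin{lemma}
$X$ is a model space.
\end{lemma}

\begin{proof}
Rescale so that $\Pi$ has curvature $\kappa=1$, $0$ or $-1$, and fix $o\in X$. Accordingly, let $k(x,y)$ be
\[
\cos|xy|,\qquad \tfrac12(|ox|^2+|oy|^2-|xy|^2),\qquad\text{or}\qquad\cosh|xy| .
\]
Let $V$ be the span of the functions $k_x=k(x,\cdot)$, with the nondegenerate bilinear form given by $(k_x,k_y)=k(x,y)$. A point and a line of $X$ can be moved together into $\Pi$. So the trigonometry of $\Pi$ shows that, for $z$ on the line through $p$ and $q$, the vector $k_z$ is the same linear combination of $k_p$ and $k_q$ as in the usual linear model of $\Pi$.

In particular, the nonnegative multiples of the vectors $k_x$ form a convex cone, and each element of $V$ has the form $ak_p-bk_q$. Since $o,p,q$ embed in $\Pi$, the form is positive definite when $\kappa\geqslant0$, and negative definite on $k_o^\perp$ when $\kappa=-1$. Hence $x\mapsto k_x$ embeds $X$ isometrically in a model space. The image is complete and flat, so it is itself a model space.
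\end{proof}

Theorem \ref{thm:1} is proved.

\section{Geodesic Urysohn spaces}\label{sec:urysohn}

The class $\M_{\delta,C}$ has the amalgamation property. Indeed, let $p$ and $q$ be the distance vectors of two one-point extensions of $A$, and put the new points at distance $\|p-q\|$, identifying them if $p=q$. The triangle inequalities and the bound $\delta$ are clear. For $a,b\in A$,
\[
p(a)+q(a)+p(b)-q(b)\leqslant p(a)+p(b)+d(a,b)\leqslant C,
\]
and the same holds with $p$ and $q$ exchanged. So perimeters are at most $C$.

The space $\U_{\delta,C}$ is now obtained by Urysohn's method. By repeated amalgamation, build a countable space with age contained in $\M_{\delta,C}$ in which, over every finite set, a dense set of the allowed distance vectors is realized. Let $\U_{\delta,C}$ be its completion. Let $p$ be an allowed vector over a finite $A\subset\U_{\delta,C}$. Extending $p$ by amalgamation to points of the countable space near $A$, we see that $p$ is approximately realized. If $y$ realizes a vector $q$, then $p$ remains allowed when we also prescribe the distance $\|p-q\|$ to $y$. So approximate realizations can be chosen to form a Cauchy sequence, and $p$ is realized exactly.

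Hence $\U_{\delta,C}$ has age $\M_{\delta,C}$ and is ultrahomogeneous, by back and forth. It is complete and has midpoints, so it is geodesic. Back and forth also shows that a complete separable ultrahomogeneous space is determined by its age. Finally, placing points one at a time with the amalgam above gives:
\begin{equation}\label{eq:stable}
\begin{gathered}
\text{if the distances in an $n$-tuple of $\U_{\delta,C}$ are within $\eps$ of those of }B\in\M_{\delta,C},\\
\text{then the tuple is within $n\eps$ of an isometric copy of } B.
\end{gathered}
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:2}]
Model spaces are well known to be ultrahomogeneous. By theorem \ref{thm:1} and the above, it only remains to exclude branching real trees. By homogeneity, such a tree has branches of a fixed length attached at all points of some segment. Their tips form an uncountable uniformly separated set, so the tree is not separable.
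\end{proof}

Theorem \ref{thm:1} does not require separability, and this lets us apply it to classes.

\begin{lemma}\label{lem:classes}
Every geodesic amalgamation class $\K$ is the age of a space as in theorem \ref{thm:1}.
\end{lemma}

\begin{proof}
Call a metric space a $\K$-space if its age is contained in $\K$. As $\K$ is closed under limits, completions of $\K$-spaces are $\K$-spaces, and by compactness $\K$-spaces can be amalgamated over any nonempty subspace. By iterated amalgamation, every $\K$-space $Y$ lies in a complete $\K$-space $Y'$ such that pairs of points of $Y$ have midpoints in $Y'$ and every isometry between subsets of $Y$ extends to an element of $\iso(Y')$. Start from a space with age $\K$ and repeat this $\omega_1$ times, taking unions at limit stages. Every countable subset of the final union lies in one of the complete stages. So the union is complete, geodesic and ultrahomogeneous.
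\end{proof}

\section{Ramsey property and extreme amenability}

A \emph{completion} of an edge-labelled graph in a class $\K$ is a map into a member of $\K$ which sends each edge to a pair whose distance is its label. We use the following case of the theorem of Hubi\v{c}ka and Ne\v{s}et\v{r}il on locally finite classes \cite{HN}. \emph{Let $\K$ be a hereditary class of finite metric spaces with amalgamation without identifications. Suppose that for every finite set $S$ of distances there is $n$ such that a finite $S$-labelled graph has a completion in $\K$ as soon as all its subgraphs on at most $n$ vertices have one. Then the class of all linear orderings of members of $\K$ has the Ramsey property.}

\begin{lemma}\label{lem:ramsey}
If $2\delta<C<\infty$, the class of all linear orderings of members of $\M_{\delta,C}$ has the Ramsey property.
\end{lemma}

\begin{proof}
Since $C>2\delta$, two new points with equal distance vectors can be put at a small positive distance. So identifications are not needed in amalgams.

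The completion below is a continuous form of the one in \cite{ABH}. Put $D=C/2>\delta$. Given a graph $G$ with labels in a finite set $S\subset\,]0,\delta]$, form its double, with vertices $x$ and $x^*$ for $x\in G$, where $x^{**}=x$. An edge $xy$ with label $s$ gives edges $xy$, $x^*y^*$ of length $s$ and edges $xy^*$, $x^*y$ of length $D-s$. Let $\rho$ be the path distance, possibly infinite. We claim that $G$ has a completion if and only if
\begin{equation}\label{eq:double}
\rho(x,x^*)\geqslant D\qquad\text{for all } x .
\end{equation}
The condition is necessary, because for $A\in\M_{\delta,C}$ the formulas $d(a^*,b^*)=d(a,b)$ and $d(a,b^*)=D-d(a,b)$ define a metric on the double of $A$. Conversely, \eqref{eq:double} gives $\rho(u,v)+\rho(u,v^*)\geqslant D$, so we may define
\[
d(u,v)=\begin{cases}\rho(u,v)&\text{if }\rho(u,v)<D/2,\\ D-\rho(u,v^*)&\text{if }\rho(u,v^*)<D/2,\\ D/2&\text{otherwise.}\end{cases}
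\]
Then $d\leqslant\rho$ and $d(u,v)+d(u,v^*)=D$, so $d$ extends the labels. Every triple has perimeter at most $2D$. This is clear if two sides are at most $D/2$, while if $d(u,v),d(v,w)>D/2$ then
\[
d(u,w)\leqslant\rho(u,v^*)+\rho(v^*,w)=2D-d(u,v)-d(v,w).
\]
For the triple $u,v^*,w$, the perimeter bound is the triangle inequality for $u,v,w$. Finally $\rho(x,y^*)\geqslant D-\delta$ for $x,y\in G$, so $d\leqslant\delta$ on $G$. Thus $(G,d)\in\M_{\delta,C}$.

All edges of the double have length at least $\min(S\cup\{D-\delta\})$. A failure of \eqref{eq:double} is therefore witnessed by a bounded number of vertices.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:3}]
Let $\K=\M_{\delta,C}$ with $\delta=\infty$ or $C>2\delta$. The Ramsey property is given by \cite{N1} or by lemma \ref{lem:ramsey}. The ordering property follows by the usual Sierpi\'nski argument. Given an ordered $A$, let $m=C/4$, or any $m>\operatorname{diam}A$ if $\delta=\infty$. Insert between consecutive points of $A$ new points at distance $m$ from all others. Let $B$ consist of this ordered space and of its reverse, with all remaining distances equal to $m$. Let $Z$ be a Ramsey witness for $B$ and for $2$-colorings of pairs at distance $m$. Given a second ordering of $Z$, color these pairs according to whether the two orderings agree on them. A monochromatic copy of $B$ contains a copy of $A$ for the second ordering. It remains to embed in one space the witnesses $Z$ for all orderings of $A$.

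For the converse, we use lemma \ref{lem:classes} and theorem \ref{thm:1}, and show that in all other cases the Ramsey property already fails for colorings of points. In a sphere or in a member of $\M_{\delta,2\delta}$ with $\delta<\infty$, the pairs at distance $\delta$ form a matching, and we can give their ends different colors. In Euclidean spaces, the coloring $\lfloor\|x\|^2\rfloor \bmod 4$ has no monochromatic three-term progression with unit step \cite{E}. Finally let $X$ be a hyperbolic space or an ultrahomogeneous real tree. It has arbitrarily long geodesics, in the second case because (E) prolongs local geodesics. Color $x$ by the parity of $\lfloor|ox|\rfloor$. Along a monochromatic geodesic progression with unit step, $\lfloor|ox|\rfloor$ is constant. But the midpoint $z$ of $p$ and $q$ satisfies $|oz|\leqslant\max(|op|,|oq|)-\frac12|pq|+\Delta$ for a constant $\Delta$. So such progressions have bounded length.
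\end{proof}

\begin{proof}[Proof of theorem \ref{thm:4}]
By a theorem of Melleray and Tsankov \cite{MT}, $\iso(X)$ is extremely amenable if and only if the following holds. For all finite $A,B\subset X$, every $\eps>0$ and every $\chi:X^A\to[0,1]$ which is $1$-Lipschitz for the maximum metric, there is a copy of $B$ in $X$ such that $\chi$ varies by at most $\eps$ on the isometric embeddings of $A$ into that copy.

Let $X=\U_{\delta,C}$ with $\delta<\infty$, and order $A$ as $a_1<\dots<a_n$. Take $\theta<1$ close to $1$. On $B'=B\times\{1,\dots,n\}$, put distinct points $(b,i)$ and $(b',j)$ at distance $\theta d(b,b')$ if $b\neq b'$, and at a small distance $\eta$ otherwise. Order $B'$ by the second coordinate first. Then $B'\in\M_{\theta\delta,C'}$, where $C'=\min(C,3\theta\delta)>2\theta\delta$. By lemma \ref{lem:ramsey}, $X$ contains a copy of $B'$ in which $\chi$ varies by at most $\eps/2$ on the increasing tuples isometric to $A$ rescaled by $\theta$. By \eqref{eq:stable}, there is a copy of $B$ within $|B|(1-\theta)\delta$ of the points $(b,1)$. An embedding $e$ of $A$ into this copy is within $\eta+|B|(1-\theta)\delta$ of the increasing tuple $((e(a_i),i))_{i\leqslant n}$. So this copy works when $\eta$ and $1-\theta$ are small.

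The other positive cases are in \cite{GM,P}. For a finite-dimensional model space, $\iso(X)$ is nontrivial and locally compact, so it acts freely on a compact space by Veech's theorem \cite{V}. For the infinite-dimensional hyperbolic space (see also \cite{D}), let $A$ be a point and $\chi(x)=\operatorname{dist}(|ox|,2\mathbb{Z})$. By the midpoint inequality above, $\chi$ varies by at least $1/2$ on every sufficiently long geodesic progression with small step.
\end{proof}

\section{Remarks for further studies}

Section \ref{sec:nobigons} and lemma \ref{lem:steer} use homogeneity only for triples, while lemmas \ref{lem:unlock} and \ref{lem:move} use larger sets. We do not know whether theorem \ref{thm:1} holds for spaces which are only homogeneous for triples. We have also used exact geodesics throughout, and we do not know whether a complete ultrahomogeneous length space must be geodesic. Finally, nothing here applies to classes with finitely many distances, since all our arguments move points by small amounts. For those classes a complete answer to the problem of \cite{KPT} will need other ideas.

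\end{document}
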